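\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hg}{\widehat{\gamma}}
\newcommand{\hr}{\widehat{\rho}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\ta}{\widetilde{a}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp Landau Damping for Hartree--Fock Homogeneous Equilibria\\ in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the asymptotic stability of translation-invariant equilibria of the Hartree--Fock equation with short-range interactions in $\RR^d$, for every $d\ge1$. The exchange term need not be small. We assume instead that the dispersion relation of the equilibrium is uniformly convex and that an operator-valued Penrose condition holds; the latter is necessary for uniform linear damping. The density and its derivatives decay at exactly the free rates. For $d\ge2$ the perturbation scatters to a linear solution. For $d=1$ it scatters after a logarithmic phase correction, which in general cannot be removed, even when the direct and exchange potentials coincide. This extends a theorem of Nguyen and You, which requires $d\ge3$ and a small exchange potential, and loses a factor $t^\delta$ in the rates.
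\end{abstract}

\tableofcontents

\section{Introduction}

In the Hartree--Fock approximation, a gas of fermions is described by a self-adjoint operator $\Gamma$ on $L^2(\RR^d)$ which solves
\begin{equation}\label{HF}
i\partial_t\Gamma=[-\Delta+\cP_\Gamma,\Gamma],\qquad \cP_\Gamma=w_1\star\rho_\Gamma-\mathcal X_\Gamma .
\end{equation}
Here $\rho_\Gamma(x)=\Gamma(x,x)$ is the density, and the exchange operator $\mathcal X_\Gamma$ has kernel $w_2(x-y)\Gamma(x,y)$. The physical model has $w_1=w_2$, and $w_2=0$ gives the Hartree equation. Each Fourier multiplier $\gamma_g=g(-i\nabla)$ with $g\in L^1$ is a steady state. We study localized perturbations $\gamma=\Gamma-\gamma_g$ for large positive times.

For the Hartree equation this problem goes back to Lewin and Sabin \cite{LS1,LS2}, who proved scattering for $d=2$. Further scattering results in dimensions $d\ge2$ are in \cite{CHP,CdS,Had,BHS}, and phase mixing estimates for $d\ge3$ are due to You \cite{You} and Smith \cite{Smith}. For the classical screened Vlasov--Poisson system, see \cite{BMM} for $d=3$, \cite{HNX} for $d=2$, and \cite{Wei} for $d=1$ near vacuum.

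With exchange, we know of two nonlinear results near $\gamma_g\neq0$. Collot, Danesi, de Suzzoni and Mal\'ez\'e \cite{CDSM} proved scattering for $d\ge4$, for random fields, when the product of suitable norms of $w_1=w_2$ and $\nabla g$ is small. Nguyen and You \cite{NY} treated $d\ge3$ with $w_2$ small. They obtained the rates $t^{-d(1-1/q)-n+\delta}$ for $\partial_x^n\rho_\gamma$ in $L^q$ and $t^{-d/2+\delta}$ for scattering, with $\delta>0$. Near vacuum, Mal\'ez\'e \cite{Mal} showed that for $d=1$ and $w_1=w_2$ a cancellation between the direct and exchange terms yields linear scattering. For Coulomb interactions, see \cite{KLYY} near vacuum and \cite{Dan} for the linearized equation.

In this paper we remove the three restrictions in \cite{NY}: the dimension, the smallness of $w_2$, and the loss $t^\delta$. We are not aware of an earlier asymptotic stability result for \eqref{HF} near $\gamma_g\ne0$ in dimension one, even when $w_2=0$.

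\subsection{Equilibria and potentials}

Fix $d\ge1$ and an integer $N>d$, with $N\ge13$ if $d=1$. Put $M=N+2$ and $m=\max\{d,2\}$, and fix $\sigma>d+m$. We write $C^j$ for the space of functions whose derivatives of order at most $j$ are bounded and continuous. The Hamiltonian of the equilibrium is, up to a constant,
\[
H_\infty=-\Delta-\mathcal X_{\gamma_g}=\omega(-i\nabla),\qquad \omega(p)=|p|^2-(2\pi)^{-d}(\hw_2\star g)(p).
\]
For $r\ge0$, $e\in\mathbb S^{d-1}$ and $k=re$, define
\begin{gather*}
\tA(p)=\int_{-1/2}^{1/2}e\cdot\nabla\omega(p+\theta k)\,d\theta,\qquad
\ta(p)=\int_{-1/2}^{1/2}e\cdot\nabla g(p+\theta k)\,d\theta,\\
K_ku(p)=(2\pi)^{-d}\int\big(\hw_1(k)-\hw_2(p-p')\big)u(p')\,dp'.
\end{gather*}
The linear response of the equilibrium is described by the operators
\begin{equation}\label{defL}
\cK(\tau)V=iK_k\big(e^{-i\tau\tA}\,\ta V\big),\qquad
\cL(\lambda)=\int_0^\infty e^{-\lambda\tau}\cK(\tau)\,d\tau,
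\end{equation}
which act on functions of $p$ and depend on $(r,e)$. We make the following assumptions.

\begin{itemize}
\item[\textbf{(H1)}] $g\in C^{N+3}$, $0\le g\le1$, and $|\partial^\alpha g(p)|\lesssim\jp p^{-2m}$ for $|\alpha|\le N+3$.
\item[\textbf{(H2)}] $\hw_1,\hw_2$ are real and even, $\hw_1\in C^0$, and $\hw_2\in W^{2N+6,\infty}$. If $d=1$, also $\hw_1\in C^1$.
\item[\textbf{(H3)}] $\nabla^2\omega\ge\theta_0I$ for some $\theta_0>0$.
\item[\textbf{(H4)}] For all $r\ge0$, $e\in\mathbb S^{d-1}$ and $\Re\lambda\ge0$, the only solution $V\in C^M$ of $V=\cL(\lambda)V$ is $V=0$.
\end{itemize}

Assumption (H3) is the ellipticity condition of \cite{CDSM}. Under (H1)--(H3) the integral in \eqref{defL} converges for $\Re\lambda\ge0$, see \eqref{Kdecay}. When $w_2=0$, the operator $\cL(\lambda)$ has rank at most one and (H4) is the usual Penrose--Lindhard condition. No sign, radial symmetry or smallness is imposed on the potentials.

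\subsection{Main results}

We represent an operator with kernel $\gamma(x,y)$ by
\[
\hg(k,p)=(2\pi)^{-d}\iint e^{-i(p+k/2)\cdot x+i(p-k/2)\cdot y}\gamma(x,y)\,dx\,dy,
\]
so that $\|\gamma\|_{\rm HS}=\|\hg\|_{L^2}$. With the weight $W_k(p)=(\jp{p+k/2}^{-m}+\jp{p-k/2}^{-m})^{-1}$, set
\[
\|u\|_{k,n}=\jp k^\sigma\|W_ku\|_{H^n_p},\qquad \|\mu\|_{X^n}=\sup_k\|\mu(k,\cdot)\|_{k,n}.
\]

\begin{theorem}\label{thm:main}
Let $d\ge1$ and assume {\rm(H1)--(H4)}. There is $\epsilon_0>0$ with the following property. Let $\gamma_0$ be self-adjoint, and let $\epsilon=\|\hg_0\|_{X^N}$ if $d\ge2$ and $\epsilon=\|\hg_0\|_{X^N}+\|\partial_k\hg_0\|_{X^1}$ if $d=1$. If $\epsilon\le\epsilon_0$, then \eqref{HF} has a global solution $\Gamma=\gamma_g+\gamma$ with $\gamma(0)=\gamma_0$, unique in the class of Lemma \ref{lem:local}. With $N_*=N$ for $d\ge2$ and $N_*=N-6$ for $d=1$, it satisfies
\begin{equation}\label{mainF}
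|\hr_\gamma(t,k)|+\|\widehat{\cP_\gamma}(t,k,\cdot)\|_{C^M}\lesssim\epsilon\jp k^{-\sigma}\jp{kt}^{-N_*}.
\end{equation}
For $2\le q\le\infty$ and $|\alpha|+d(1-1/q)<\min\{N_*,\sigma\}$, we have
\begin{equation}\label{mainx}
\|\partial_x^\alpha\rho_\gamma(t)\|_{L^q}\lesssim\epsilon\jp t^{-d(1-1/q)-|\alpha|}.
\end{equation}
Moreover, there is a Hilbert--Schmidt operator $\gamma_\infty$ such that, for $t\ge1$,
\begin{equation}\label{mainS}
\big\|\gamma(t)-e^{-i\Omega_t(-i\nabla)}\gamma_\infty e^{i\Omega_t(-i\nabla)}\big\|_{\rm HS}\lesssim\epsilon t^{-d/2}.
\end{equation}
Here $\Omega_t=t\omega$ if $d\ge2$. If $d=1$, then $\Omega_t$ is real and
\begin{equation}\label{mainP}
\|\Omega_t-t\omega-\Phi\log t\|_{L^\infty}\lesssim\epsilon t^{-1/4},
\end{equation}
where the real function $\Phi\in C^1$ is given by \eqref{defPhi}.
\end{theorem}

Next we give two classes of examples.

\begin{theorem}\label{thm:ex}
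Assume {\rm(H1)--(H2)}, with $g$ radial and $\hw_1\ge0$. Then {\rm(H3)} and {\rm(H4)} hold in each of the following cases.
\begin{itemize}
\item[(i)] $d\ge3$, $g>0$, and $\|\hw_2\|_{W^{2N+6,\infty}}$ is small, depending on $g$ and $w_1$.
\item[(ii)] $d\ge1$, $\hw_2$ is radial, $p\cdot\nabla g<0$ for $p\ne0$, and $\|\hw_2\|_{W^{4,1}}\|\nabla g\|_{C^2}\le c_d$, where $c_d>0$ depends only on $d$.
\end{itemize}
\end{theorem}

Case (i) is the setting of \cite{NY}. In the notation of that paper, take $N=n_0-3$ and $\sigma=\sigma_0$. The Fourier bound on the data stated after \cite[Theorem 1.1]{NY} controls our $X^N$ norm, since $\sigma_0-m>d/2$. Thus Theorem \ref{thm:main} contains that theorem, with $\delta=0$.

Case (ii) does not restrict the size of $w_1$ or of the density. For instance, let $w_1=w_2=w$ be radial, of any strength, with $0\le\hw\in W^{2N+6,\infty}\cap W^{4,1}$. Then (ii) applies to the dense Fermi--Dirac gas $g(p)=(1+e^{|p|^2/\Lambda^2-c})^{-1}$, for fixed $c\in\RR$ and all large $\Lambda$.

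The last theorem shows in what sense Theorem \ref{thm:main} is optimal.

\begin{theorem}\label{thm:opt}
\begin{itemize}
\item[(a)] Under {\rm(H1)--(H3)}, assumption {\rm(H4)} holds if and only if the solutions of the linearized equation satisfy, uniformly in $k\neq0$,
\[
|k|^{1/2}\jp k^\sigma\big\|\jp{kt}^N\widehat{\cP_\gamma}(t,k,\cdot)\big\|_{L^2(\RR_+;C^M)}\lesssim\|\hg_0(k,\cdot)\|_{k,N}.
\]
\item[(b)] In Theorem \ref{thm:main}, let $\gamma_0=\epsilon\gamma^0$, where $\gamma^0$ is fixed and $\hr_{\gamma^0}$ is continuous and nonzero at $k=0$. For small $\epsilon>0$, the reverse of inequality \eqref{mainx} also holds for $t\ge1$.
\item[(c)] In Theorem \ref{thm:main}, let $d=1$ and $g'\ne0$ a.e. If $\Phi$ is not constant, then $e^{itH_\infty}\gamma(t)e^{-itH_\infty}$ has no limit in the Hilbert--Schmidt norm. This occurs in the following case: $g$ is even with $pg'(p)<0$ for $p\ne0$; $w_1=w_2=\eta w$ with $\hw$ not constant; $\gamma_0=\epsilon\gamma^0$ with $\widehat{\gamma^0}(0,0)\ne0$; and first $\eta\neq0$, then $\epsilon>0$, are taken small.
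\end{itemize}
\end{theorem}

By (c), linear scattering holds in general only for $d\ge2$, and the cancellation found in \cite{Mal} does not survive at positive density. Our assumptions exclude Coulomb potentials and the Fermi sea at zero temperature. We have not optimized the regularity required when $d=1$.

\subsection{Difficulties and main ideas}

With exchange, the self-consistent field $V=\widehat{\cP_\gamma}$ depends on the momentum $p$. We keep the whole of $V$ as the unknown of a Volterra equation and invert it by Fredholm theory. This replaces the smallness of $w_2$.

The loss $t^\delta$ in \cite{NY} comes from echo resonances whose location depends on $p$, together with the growth of the top derivatives of the profile. We do not analyze these resonances. We measure the profile in $L^\infty_kH^N_p$ and the field in $L^\infty_kL^2_t$. Smoothing estimates of Kato type \cite{Kato} then show that the linearized flow loses no derivative, so it suffices to bound the nonlinearity in $L^1_tH^N_p$ for each $k$. Only one term is delicate, and it gains $t^{-d/2}$ because it is essentially a convolution with $e^{-it\omega}$. The argument needs $t^{-d/2}\in L^2(1,\infty)$ and $|k|^{-1}\in L^1_{\rm loc}$, and both hold exactly when $d\ge2$. The $L^\infty_kL^2_t$ norm was used for the Vlasov equation in \cite{BMM}, $L^2_t$ bounds on the density are central in \cite{LS2,CHP}, and our weights are adapted from \cite{NY}.

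For $d=1$ both conditions fail logarithmically. As for the cubic Schr\"odinger equation \cite{HN,KP}, we let the top norm grow slowly and remove a phase from the profile in a low norm. Two further ingredients are needed. The commutator structure gains a factor $|k|+\jp t^{-1}$, which gives the sharp decay of $V$. A Besov norm at top order avoids the divergent sum over the frequencies $t^{-1}\le|k|\le1$.

\subsection{Notation}

For functions of $x$ we write $\widehat u(k)=\int e^{-ik\cdot x}u(x)\,dx$. We set $\jp x=(1+|x|^2)^{1/2}$, $\|u\|_{H^n}=\|\jp\nabla^nu\|_{L^2}$, and $\delta_ku(p)=u(p+k/2)-u(p-k/2)$. Implicit constants may depend on $d,N,\sigma,g,w_1,w_2$, but never on $t$ or $k$. Assumptions (H1)--(H3) are in force unless stated otherwise.

\section{Preliminaries}

\subsection{Perturbations}

The perturbation solves $i\partial_t\gamma=[H_\infty,\gamma]+[\cP_\gamma,\gamma_g]+[\cP_\gamma,\gamma]$. Since $\hg(k,p)$ is the kernel of $\gamma$ in momentum space at $(p+k/2,p-k/2)$, we have $\hr_\gamma(k)=\int\hg(k,p)\,dp$ and $\widehat{\cP_\gamma}(k,\cdot)=K_k\hg(k,\cdot)$. Products of operators are represented by
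\begin{equation}\label{prod}
\begin{aligned}
(Q\circ u)(k,p)&=\int Q(\ell,p+\tfrac{k-\ell}2)\,u(k-\ell,p-\tfrac\ell2)\,d\ell,\\
(u\circ Q)(k,p)&=\int Q(\ell,p-\tfrac{k-\ell}2)\,u(k-\ell,p+\tfrac\ell2)\,d\ell .
\end{aligned}
\end{equation}
Put $A_k=\delta_k\omega=|k|\tA$ and $a_k=\delta_kg=|k|\ta$, and define
\[
\mu=e^{itA_k}\hg,\qquad V=K_k(e^{-itA_k}\mu),\qquad Q=e^{itA_k}V,\qquad v(t,k)=\jp k^\sigma\|V(t,k,\cdot)\|_{C^M}.
\]
The profile $\mu$ represents $e^{itH_\infty}\gamma e^{-itH_\infty}$, and the equation becomes
\begin{equation}\label{profile}
i\partial_t\mu=-a_kQ+F,\qquad F=Q\circ\mu-\mu\circ Q.
\end{equation}
Self-adjointness means that $\mu(-k,p)=\overline{\mu(k,p)}$. The same then holds for $Q$, and $(\mu\circ Q)(k,p)=\overline{(Q\circ\mu)(-k,p)}$.

\subsection{Elementary lemmas}

We have $|\partial^\alpha W_k^{\pm1}|\lesssim W_k^{\pm1}$ and $\|W_k^{-1}\|_{L^2}\lesssim1$. In particular $\|u\|_{k,n}$ is comparable to $\sum_{|\alpha|\le n}\|\partial^\alpha u\|_{k,0}$ and controls $\jp k^\sigma\|u\|_{W^{n,1}}$. Uniformly in $(r,e)$,
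\begin{equation}\label{symb}
e\cdot\nabla\tA\ge\theta_0,\qquad\|\nabla\tA\|_{C^{2M}}\lesssim1,\qquad|\partial^\alpha\ta|\lesssim\jp k^{-1}W_k^{-2}\quad(|\alpha|\le M).
\end{equation}
For the last bound, use the definition of $\ta$ when $|k|\le1$ and $\ta=\delta_kg/|k|$ when $|k|\ge1$.

\begin{lemma}\label{lem:mix}
Uniformly in $(r,e)$, we have
\begin{align}
\Big|\int e^{-i\tau\tA}u\,dp\Big|&\lesssim\jp\tau^{-n}\|u\|_{W^{n,1}},&&0\le n\le M,\label{mix}\\
\big\|\jp\tau^ne^{-i\tau\tA}u\big\|_{L^2_\tau H^{-n-1}}&\lesssim\|u\|_{H^n},&&0\le n\le N,\label{kato}\\
\Big\|\int e^{i\tau\tA}G(\tau)\,d\tau\Big\|_{H^n}&\lesssim\|\jp\tau^nG\|_{L^2_\tau H^{n+1}},&&0\le n\le N.\label{katodual}
\end{align}
\end{lemma}

\begin{proof}
Choose coordinates with $e=e_1$. By \eqref{symb}, the map $p\mapsto(\tA(p),p_2,\dots,p_d)$ is a diffeomorphism of $\RR^d$, and it and its inverse have uniformly bounded derivatives of orders $1$ to $M+1$. It preserves all the norms above, so we may assume $\tA=p_1$. Then \eqref{mix} follows by integration by parts. The square of the left side of \eqref{kato} is a multiple of
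\[
\iint\jp\tau^{2n}\jp{y-\tau e}^{-2n-2}|\widehat u(y)|^2\,dy\,d\tau .
\]
We conclude using $\jp\tau\lesssim\jp y\jp{y-\tau e}$ and $\int\jp{y-\tau e}^{-2}d\tau\lesssim1$. The function in \eqref{katodual} has Fourier transform $\int\widehat G(\tau,y-\tau e)\,d\tau$. Here we use $\jp y\lesssim\jp\tau\jp{y-\tau e}$ and the Cauchy--Schwarz inequality in $\tau$.
\end{proof}

From \eqref{mix} and \eqref{symb} we get, for $n\le N$ and $j\le M$,
\begin{equation}\label{field}
\jp k^\sigma|\hr_\gamma(t,k)|+v(t,k)\lesssim\jp{kt}^{-n}\|\mu(t)\|_{k,n},\qquad
\jp k^\sigma\|Q(t,k,\cdot)\|_{C^j}\lesssim\jp{kt}^jv(t,k).
\end{equation}
Here and below $\|\mu\|_{k,n}$ stands for $\|\mu(k,\cdot)\|_{k,n}$. Let
\[
B=B(k,\ell)=\min\{\jp\ell,\jp{k-\ell}\}^{m-\sigma},\qquad\text{so that}\quad B\le1,\quad\int B\,d\ell\lesssim1.
\]

\begin{lemma}\label{lem:prod}
For $0\le n\le N$ and any functions $Q,u$,
\begin{equation}\label{prod1}
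\|Q\circ u\|_{k,n}+\|u\circ Q\|_{k,n}\lesssim\sum_{j=0}^n\int B\jp\ell^\sigma\|Q(\ell,\cdot)\|_{C^{n-j}}\|u\|_{k-\ell,j}\,d\ell .
\end{equation}
Now let $Q=e^{itA_\ell}V$ for some function $V(\ell,p)$. Put $v(\ell)=\jp\ell^\sigma\|V(\ell,\cdot)\|_{C^M}$ and $Q^\alpha=(it\nabla A_\ell)^\alpha Q$. Then, for $1\le n\le N$,
\begin{equation}\label{prod2}
\|Q\circ u\|_{k,n}\lesssim\sum_{|\alpha|=n}\|Q^\alpha\circ u\|_{k,0}+\sum_{j=1}^n\|u\|_{X^j}\int B\jp{\ell t}^{n-j}v\,d\ell .
\end{equation}
Finally, let $t\ge1$ and $u(k,p)=e^{-i\delta_k\Theta(p)}\nu(k,p)$, where $\Theta$ is real and $\|\nabla^2\Theta\|_{C^d}\le\theta_0t/2$. Then, for $|\alpha|\le N$ and $j_0=\lfloor d/2\rfloor+1$,
\begin{equation}\label{prod3}
\|Q^\alpha\circ u\|_{k,0}\lesssim t^{-d/2}\big\|B\jp{\ell t}^{|\alpha|}v\big\|_{L^2_\ell}\|\nu\|_{X^{j_0}}.
\end{equation}
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{weight}
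\jp k^\sigma W_k(p)\lesssim B\jp\ell^\sigma\jp{k-\ell}^\sigma W_{k-\ell}(p\mp\ell/2).
\end{equation}
By symmetry, consider the minus sign. Let $\xi_\pm=p\pm k/2$ and $\beta=\min\{\jp\ell,\jp{k-\ell}\}$. Then $\jp k\lesssim\jp\ell\jp{k-\ell}/\beta$. Also $\min\{\jp{\xi_+},\jp{\xi_-}\}\lesssim\beta\jp{\xi_+-\ell}$, since $\xi_+$ and $\xi_-$ are at distances $|\ell|$ and $|k-\ell|$ from $\xi_+-\ell$. As $W_{k-\ell}(p-\ell/2)$ is comparable to $\min\{\jp{\xi_+-\ell},\jp{\xi_-}\}^m$, this proves \eqref{weight}.

Estimate \eqref{prod1} follows from \eqref{weight}, the Leibniz rule and Minkowski's inequality. For \eqref{prod2}, note that $\|\partial^\alpha Q-Q^\alpha\|_{L^\infty_p}\lesssim\jp{\ell t}^{|\alpha|-1}\|V\|_{C^M}$. Hence every term of the Leibniz expansion other than $Q^\alpha\circ u$, $|\alpha|=n$, is bounded by the last sum.

For \eqref{prod3}, put $\Psi=t\omega+\Theta$. Dropping a factor of modulus one that does not depend on $\ell$, we find
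\[
\jp k^\sigma W_k(p)|Q^\alpha\circ u|(k,p)=\Big|\int e^{-i\Psi(p+k/2-\ell)}b(\ell,p)\,d\ell\Big|,
\]
where
\[
b(\ell,p)=\jp k^\sigma W_k(p)\,\big((it\nabla A_\ell)^\alpha V\big)(\ell,p+\tfrac{k-\ell}2)\,\nu(k-\ell,p-\tfrac\ell2).
\]
By \eqref{weight} and \eqref{symb}, $\|b(\ell,\cdot)\|_{H^{j_0}}\lesssim B\jp{\ell t}^{|\alpha|}v(\ell)\|\nu\|_{X^{j_0}}$. Write $b(\ell,p)=(2\pi)^{-d}\int e^{ip\cdot y}\,\widehat b(\ell,y)\,dy$. For each $y$ the $\ell$ integral is a convolution with $e^{-i\Psi}$. By Lemma \ref{lem:osc}, the $L^2_p$ norm is therefore at most
\[
Ct^{-d/2}\int\|\widehat b(\cdot,y)\|_{L^2_\ell}\,dy\lesssim t^{-d/2}\|b\|_{L^2_\ell H^{j_0}_p}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
For self-adjoint data in $X^N$, equation \eqref{profile} has a unique maximal solution $\mu\in L^\infty_{\rm loc}([0,T^*);X^N)$. It is self-adjoint and satisfies
\begin{equation}\label{tame}
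\|a_kQ\|_{X^N}\lesssim\|\mu\|_{X^N},\qquad\|F\|_{X^N}\lesssim\|\mu\|_{X^{N-1}}\|\mu\|_{X^N}.
\end{equation}
If $T^*<\infty$, then $\|\mu(t)\|_{X^{N-1}}$ is unbounded on $[0,T^*)$.
\end{lemma}

\begin{proof}
By \eqref{field}, $\jp\ell^\sigma\|Q(t,\ell,\cdot)\|_{C^j}\lesssim\|\mu\|_{X^j}$ for $j\le N$. With \eqref{symb} and \eqref{prod1}, this gives \eqref{tame} and the corresponding bilinear bound, uniformly in $t$. Picard iteration then applies, and it preserves self-adjointness. The last claim follows from \eqref{tame} and Gronwall's lemma.
\end{proof}

\section{Linear analysis}

Fix $(r,e)$. In the rescaled time $\tau=|k|t$, equation \eqref{profile} has the form
\begin{equation}\label{lin}
i\partial_\tau u=-\ta\,e^{i\tau\tA}V+G,\qquad V=K_k(e^{-i\tau\tA}u),
\end{equation}
with $G=F/|k|$. We study \eqref{lin} for a general forcing $G$, and we allow $r=0$. Integration in time gives
\begin{equation}\label{volt}
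V=S+\int_0^\tau\cK(\tau-s)V(s)\,ds,\qquad S(\tau)=K_k\Big(e^{-i\tau\tA}\Big(u(0)-i\int_0^\tau G\,ds\Big)\Big).
\end{equation}

\subsection{The Penrose--Lindhard operator}

Let $Y_k$ be the Hilbert space with norm $\|W_k^{-1}V\|_{H^M}$. Then $C^M\subset Y_k$ uniformly in $k$, and the inclusion $C^{M+1}\subset Y_k$ is compact by the Arzel\`a--Ascoli theorem. By \eqref{symb}, $\|\ta V\|_{W^{M,1}}\lesssim\jp k^{-1}\|V\|_{Y_k}$. Since $\hw_2\in C^{2M+1}$, estimate \eqref{mix} yields
\begin{equation}\label{Kdecay}
\|\cK(\tau)\|_{Y_k\to C^{M+1}}\lesssim\jp k^{-1}\jp\tau^{-M}.
\end{equation}
Thus $\cL(\lambda)$ is compact on $Y_k$ for $\Re\lambda\ge0$.

\begin{lemma}\label{lem:inv}
Assumption {\rm(H4)} holds if and only if $I-\cL(\lambda)$ is invertible on $Y_k$, with an inverse bounded uniformly in $r>0$, $e\in\mathbb S^{d-1}$ and $\Re\lambda\ge0$. In that case the bound also holds for $r=0$.
\end{lemma}

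\begin{proof}
For large $r$ we have $\|\cL(\lambda)\|\le1/2$ by \eqref{Kdecay}. For bounded $r$, the norms of $Y_k$ and $Y_0$ are uniformly equivalent. By dominated convergence, $W_0e^{-i\tau\tA}\ta\in L^2$ depends continuously on $(\tau,r,e)$. As $K_k:L^1\to C^M$ is continuous in $k$, the operator $\cK(\tau)$ on $Y_0$ is norm continuous in $(\tau,r,e)$. By \eqref{Kdecay}, $\cL$ is then norm continuous in $(\lambda,r,e)$. By the Riemann--Lebesgue lemma it tends to zero as $|\lambda|\to\infty$, uniformly for bounded $r$.

It remains to consider a compact set of parameters. There (H4) and the Fredholm alternative give invertibility, and continuity gives a uniform bound. Conversely, an inequality $\|V\|\le C\|(I-\cL(\lambda))V\|$ that is uniform in $r>0$ passes to the limit $r=0$, and implies (H4).
\end{proof}

\subsection{Linear estimates}

\begin{proposition}\label{prop:lin}
Assume {\rm(H4)}. For $0\le n\le N$, solutions of \eqref{lin} satisfy
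\[
\sup_{[0,T]}\|u\|_{k,n}+\jp k^\sigma\|\jp\tau^nV\|_{L^2(0,T;C^M)}\lesssim\|u(0)\|_{k,n}+\int_0^T\|G\|_{k,n}\,d\tau,
\]
uniformly in $T$ and $(r,e)$. Consequently, if $i\partial_t\mu=-a_kQ+F$ with any forcing $F$, then
\begin{equation}\label{linest}
\sup_{[0,T]}\|\mu\|_{k,n}+|k|^{1/2}\|\jp{kt}^nv\|_{L^2(0,T)}\lesssim\|\mu(0)\|_{k,n}+\int_0^T\|F\|_{k,n}\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Extend $G$ by zero after time $T$, and let $E=\|W_ku(0)\|_{H^n}+\int\|W_kG\|_{H^n}d\tau$. By duality, $\|K_kh\|_{C^M}\lesssim\|W_kh\|_{H^{-n-1}}$. Hence \eqref{kato} and Minkowski's inequality give $\|\jp\tau^nS\|_{L^2C^M}\lesssim E$.

The function $(I-\cL(\lambda))^{-1}$ is bounded and holomorphic in $\Re\lambda>0$. By the Paley--Wiener theorem and uniqueness for Volterra equations, the solution of \eqref{volt} obeys $\|V\|_{L^2Y_k}\lesssim\|S\|_{L^2Y_k}$, for any source $S$. For $1\le j\le n$ we have
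\[
\tau^jV=\cK*(\tau^jV)+\tau^jS+\sum_{i=1}^j\binom ji(\tau^i\cK)*(\tau^{j-i}V).
\]
The kernels $\tau^i\cK$ are integrable because $i\le M-2$. By induction on $j$, we get $\|\jp\tau^nV\|_{L^2Y_k}\lesssim E$. Inserting this in \eqref{volt} and using \eqref{Kdecay}, we obtain the same bound in $L^2C^M$. Finally,
\[
u(\tau)=u(0)-i\int_0^\tau G\,ds+i\int_0^\tau e^{is\tA}\,\ta V\,ds,
\]
and $\|W_k\ta V\|_{H^{n+1}}\lesssim\|V\|_{C^M}$. So \eqref{katodual} gives $\|W_ku(\tau)\|_{H^n}\lesssim E$. Estimate \eqref{linest} follows by rescaling time; it is trivial for $k=0$, where $a_k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}(a)]
One direction is \eqref{linest}. Conversely, assume the stated estimate. Given $r>0$ and $V_0\in Y_k$, solve \eqref{lin} with $G=0$ and $u(0)=i\ta V_0$. Then $S=\cK V_0$, and the estimate gives $\|V\|_{L^1Y_k}\lesssim\|V_0\|_{Y_k}$. The Laplace transform $\widetilde V$ of $V$ satisfies $(I-\cL(\lambda))(V_0+\widetilde V(\lambda))=V_0$ for $\Re\lambda\ge0$. So $I-\cL(\lambda)$ has a uniformly bounded right inverse. By the Fredholm alternative it is an inverse, and Lemma \ref{lem:inv} gives (H4).
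\end{proof}

\subsection{Penrose--Lindhard stability}

We now prove Theorem \ref{thm:ex}. With $z=i\lambda$, we have $\cL(\lambda)V=K_k\big(\ta V/(\tA-z)\big)$ for $\Im z>0$.

\begin{proof}[Proof of (i)]
First let $w_2=0$, so that $\tA=2p\cdot e$. Write $g=f(|p|^2)$. The marginal
\[
\varphi(s)=\int_{p\cdot e=s}g=c\int_{s^2}^\infty f(x)(x-s^2)^{(d-3)/2}\,dx
\]
is even, and $\varphi'(s)<0$ for $s>0$ because $d\ge3$ and $f>0$. Hence $b(s)=\int_{-1/2}^{1/2}\varphi'(s+\theta r)\,d\theta$ satisfies $sb(s)<0$ for $s\ne0$. A nonzero solution of $V=\cL(\lambda)V$ is constant, and gives
\[
(2\pi)^d=\hw_1(k)\int\frac{b(s)}{2s-z}\,ds,
\]
with boundary values understood for real $z$. For real $z\ne0$, the imaginary part of the integral is $\frac\pi2b(z/2)\ne0$, which is impossible. If $\Im z>0$ or $z=0$, an integral of this form that is real must equal $\int2sb(s)|2s-z|^{-2}ds<0$, which is also impossible. So (H4) holds for $w_2=0$.

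Now let $\eta=\|\hw_2\|_{W^{2N+6,\infty}}$ be small. Then (H3) holds and $|\tA-2p\cdot e|\lesssim\eta$. The kernel $\cK(\tau)$ differs from the one for $w_2=0$ by $O(\min\{\eta\jp\tau,\jp\tau^{-M}\})$ as an operator on $Y_k$, uniformly in $(r,e)$. Lemma \ref{lem:inv} and a Neumann series give (H4).
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\eta=\|\hw_2\|_{W^{4,1}}\|\nabla g\|_{C^2}\le c_d$. The derivatives of $\hw_2\star g$ of orders $1$ to $5$ are bounded by $C_d\eta$. For small $c_d$ we thus have $\nabla^2\omega\ge I$, and the constant in \eqref{mix} for $n=2$ depends only on $d$. The part of $\cL(\lambda)$ containing $\hw_2$ therefore has norm at most $C_d\eta\le1/3$ on $C^2$. The other part maps into constants. (The exchange block is also treated perturbatively in \cite{Dan}.) So if $V=\cL(\lambda)V$, there is a constant $c$ with $\|V-c\|_{C^2}\le\|V\|_{C^2}/3$, whence $\|V-c\|_{C^2}\le|c|/2$. Thus either $V=0$ or $V$ vanishes nowhere.

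Since $g$ and $\omega$ are radial, $\tA$ and $\ta$ vanish on $\{p\cdot e=0\}$. Elsewhere $\ta\tA<0$, $|\tA|\ge|p\cdot e|$ and $|\ta|\le\|\nabla^2g\|_\infty|p\cdot e|$.

Suppose that $\Im z>0$ or $z=0$. Then $u=\ta V/(\tA-z)$ lies in $L^1\cap L^2$ and $V=K_ku$. The number
\[
\int\overline u\,K_ku\,dp=\int\frac{\ta|V|^2(\tA-z)}{|\tA-z|^2}\,dp
\]
is real, so it equals $\int\ta\tA|V|^2|\tA-z|^{-2}dp\le-\|u\|_{L^2}^2/\|\nabla^2g\|_\infty$. As $\hw_1\ge0$, it is also at least $-\|\hw_2\|_{L^1}\|u\|_{L^2}^2$. For small $c_d$ this forces $u=0$, hence $V=0$.

Suppose that $z\ne0$ is real, and put $u_s=\ta V/(\tA-z-is)$ for $s>0$. As $s\to0$, we have $K_ku_s\to V$ in $C^2$, while $u_s$ stays bounded in the dual of $C^2$ by \eqref{mix}. Since $\int\overline{u_s}K_ku_s$ is real, we get $\Im\int\overline{u_s}V\to0$. This means that
\[
\int_{\{\tA=z\}}\frac{\ta|V|^2}{|\nabla\tA|}\,dS=0.
\]
On this nonempty level set $\ta$ has a strict sign. So $V$ vanishes somewhere, and therefore $V=0$.
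\end{proof}

\section{Nonlinear analysis}

From now on we assume (H1)--(H4).

\subsection{Nonlinear iterative scheme}

We run the continuity argument on the nonlinearity $F$. For $d\ge2$, set
\[
\zeta(T)=\epsilon+\sup_k\int_0^T\|F(t)\|_{k,N}\,dt .
\]
For $d=1$, put $n=N-1\ge12$ and use the $K$-functional of real interpolation,
\[
[u]_{k,R}=\inf_{u=u_0+u_1}\big(\|u_0\|_{k,n}+R^{-1}\|u_1\|_{k,n+1}\big),\qquad R\ge1.
\]
This is a norm, with $[u]_{k,1}=\|u\|_{k,n}$ and $[u]_{k,R}\le R^{-1}\|u\|_{k,N}$. Set
\[
\zeta(T)=\epsilon+\sup_{t\le T}\,\sup_{k,R}\ \jp t^{-1/8}R^{1/2}\int_0^t[F(s)]_{k,R}\,ds .
\]
In both cases $\zeta(0)=\epsilon$, and $\zeta$ is continuous on $[0,T^*)$ by \eqref{tame}.

\begin{proposition}\label{prop:iter}
There are $\zeta_0\in(0,1)$ and $C>0$ such that, if $T<T^*$ and $\zeta(T)\le\zeta_0$, then $\zeta(T)\le\epsilon+C\zeta(T)^2$.
\end{proposition}

In the proof we write $\zeta=\zeta(T)$, and all times lie in $[0,T]$. By \eqref{linest}, $\|\mu\|_{X^{N-1}}\lesssim\zeta$ for $t\le1$. Then \eqref{tame} and Gronwall's lemma give $\|F\|_{X^N}\lesssim\zeta^2$ for $t\le1$. So only the times $t\ge1$ need attention, and by symmetry it is enough to bound $Q\circ\mu$.

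\subsection{Nonlinear estimates for $d\ge2$}

By \eqref{linest},
\begin{equation}\label{high}
\|\mu(t)\|_{X^N}+\sup_\ell|\ell|^{1/2}\|\jp{\ell t}^Nv(t,\ell)\|_{L^2(0,T)}\lesssim\zeta .
\end{equation}
For $t\ge1$, estimates \eqref{prod2} and \eqref{prod3} with $\Theta=0$ give
\[
\|Q\circ\mu\|_{k,N}\lesssim\zeta\,t^{-d/2}\|B\jp{\ell t}^Nv\|_{L^2_\ell}+\zeta\int B\jp{\ell t}^{N-1}v\,d\ell .
\]
We integrate in time and apply the Cauchy--Schwarz inequality to each term, using $t^{-d/2}\in L^2(1,\infty)$ and $\|\jp{\ell t}^{-1}\|_{L^2_t}\lesssim|\ell|^{-1/2}$. By \eqref{high},
\[
\int_1^T\|Q\circ\mu\|_{k,N}\,dt\lesssim\zeta^2\Big(\int\frac{B^2}{|\ell|}\,d\ell\Big)^{1/2}+\zeta^2\int\frac B{|\ell|}\,d\ell\lesssim\zeta^2 .
\]
This proves Proposition \ref{prop:iter} for $d\ge2$.

\subsection{Low order estimates for $d=1$}

In the rest of this section $d=1$, $n=N-1$ and $\zeta_t=\zeta\jp t^{1/8}$. Define
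\[
u_{\le R}=W_k^{-1}\mathbf 1_{\{\jp\nabla\le R\}}(W_ku),\qquad u_{>R}=u-u_{\le R}.
\]
By Plancherel's theorem, $[u]_{k,R}$ is comparable to $\|u_{>R}\|_{k,n}+R^{-1}\|u_{\le R}\|_{k,n+1}$. Split the data and the forcing in this way, and apply \eqref{linest} at orders $n$ and $n+1$. By linearity,
\begin{equation}\label{top}
[\mu(t)]_{k,R}+|k|^{1/2}\big\|\jp{ks}^n\min\{1,\jp{ks}/R\}\,v(s,k)\big\|_{L^2(0,t)}\lesssim\zeta_tR^{-1/2}.
\end{equation}
Taking $R=1$ and using \eqref{field}, we get
\begin{equation}\label{rough}
\|\mu(t)\|_{X^n}\lesssim\zeta_t,\qquad v(t,k)\lesssim\zeta_t\jp{kt}^{-n}.
\end{equation}
Let $\kappa_k=\min\{1,|k|\}$. We will use $\kappa_k\jp t\le\jp{kt}$, together with
\begin{equation}\label{ints}
\int B\jp{\ell t}^{-2}\,d\ell\lesssim\jp t^{-1},\qquad\int B\kappa_\ell\jp{\ell t}^{-3}\,d\ell\lesssim\jp t^{-2}.
\end{equation}

\begin{lemma}[Sharp decay]\label{lem:sharp}
We have
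\begin{gather}
\|F(t)\|_{k,n-4}\lesssim\zeta_t^2\big(\kappa_k\jp t^{-1}+\jp t^{-2}\big),\label{Flow}\\
\jp k^\sigma|\hr_\gamma(t,k)|+v(t,k)\lesssim\zeta\jp{kt}^{5-n}\le\zeta\jp{kt}^{-7}.\label{sharp}
\end{gather}
\end{lemma}

\begin{proof}
Let $\delta_k$ act in the variable $p$, and write
\begin{equation}\label{Fsplit}
F(k,p)=\int_{|\ell|\le1}\delta_kQ(\ell,p)\,\mu(k-\ell,p)\,d\ell+\mathcal R(k,p).
\end{equation}
The two integrands in \eqref{prod} are the translates in $p$, by $\mp\ell/2$, of $Q(\ell,p\pm k/2)\mu(k-\ell,p)$. When $|\ell|\le1$, all the weights involved are comparable and $B\gtrsim1$, so removing these translations costs a factor $|\ell|$ and one derivative. The region $|\ell|>1$ is estimated as in \eqref{prod1}. With \eqref{field}, this gives for $j<n$
\begin{equation}\label{Rbound}
\|\mathcal R\|_{k,j}\lesssim\|\mu\|_{X^{j+1}}\int B\kappa_\ell\jp{\ell t}^{j+1}v\,d\ell,\qquad
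\jp\ell^\sigma\|\delta_kQ(\ell,\cdot)\|_{C^j}\lesssim\kappa_k\jp{\ell t}^{j+1}v .
\end{equation}
Take $j=n-4$. Then \eqref{rough} and \eqref{ints} give \eqref{Flow}. By \eqref{linest},
\[
\|\mu(t)\|_{k,n-4}\lesssim\zeta\big(1+\kappa_k\jp t^{1/4}\big)\lesssim\zeta\jp{kt},
\]
and \eqref{sharp} follows from \eqref{field}.
\end{proof}

\begin{lemma}[Regularity in $k$]\label{lem:dk}
Let $h(t,k)=(\kappa_k+\jp t^{-1})^{-1}$. Then $\|\partial_k\mu(t)\|_{k,1}\lesssim\zeta_t\,h(t,k)$.
\end{lemma}

\begin{proof}
The function $\mu'=\partial_k\mu$ solves
\[
i\partial_t\mu'=-a_ke^{itA_k}K_k(e^{-itA_k}\mu')-G+\partial_kF,
\]
where
\begin{align*}
G&=(\partial_ka_k+ita_k\partial_kA_k)Q+a_ke^{itA_k}\Big((\partial_kK_k)(e^{-itA_k}\mu)-itK_k(e^{-itA_k}\,\partial_kA_k\,\mu)\Big),\\
\partial_kF&=Q\circ\mu'-\mu'\circ Q+\tfrac12\big(\partial_pQ\circ\mu+\mu\circ\partial_pQ\big).
\end{align*}
Here $m=2$. The functions $\partial_ka_k$, $a_k$ and $\partial_kA_k$, and their first four $p$-derivatives, are bounded by multiples of $W_k^{-2}$, $\kappa_kW_k^{-2}$ and $\jp kW_k^{1/2}$ respectively. Moreover $W_k^{-1/2}$ is bounded in $L^2$, and $t\kappa_k\jp k\lesssim|k|t$. Thus \eqref{mix} and \eqref{field} give
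\[
\|G\|_{k,1}\lesssim\jp{kt}^{-2}\|\mu\|_{k,4}.
\]
This bound and \eqref{prod1} show that the Picard iterates of Lemma \ref{lem:local} have $k$-derivatives bounded in $X^1$. Hence $\mu$ is locally Lipschitz in $k$, and $\|\mu'(t)\|_{X^1}$, understood as an essential supremum, is locally bounded in $t$. They also justify the differentiation above.

Let $Z(t)=\sup_k\|\mu'(t)\|_{k,1}/h(t,k)$. The function $h$ increases in $t$ and satisfies
\begin{equation}\label{hslow}
h\ge\tfrac12,\qquad\int_0^t\jp{ks}^{-2}\,ds\lesssim h(t,k),\qquad h(t,k-\ell)\le2\jp{\ell t}h(t,k).
\end{equation}
By \eqref{prod1}, \eqref{sharp} and \eqref{ints}, we have $\|\partial_kF\|_{k,1}\lesssim\zeta\jp t^{-1}(Z(t)+\zeta_t)h(t,k)$. So \eqref{linest} at order one yields
\[
Z(t)\le C\zeta_t+C\zeta\int_0^t\jp s^{-1}Z(s)\,ds .
\]
For small $\zeta_0$, Gronwall's lemma gives $Z(t)\lesssim\zeta_t$.
\end{proof}

We now define the phase correction and the modified profile:
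\[
\phi(t,\xi)=\int Q(t,\ell,\xi)\,d\ell,\qquad\Theta(t,\xi)=\int_0^t\phi(s,\xi)\,ds,\qquad\nu=e^{i\delta_k\Theta}\mu .
\]
The function $\phi$ is real by self-adjointness. By \eqref{sharp} and \eqref{field}, $\|\phi\|_{C^3}\lesssim\zeta\jp t^{-1}$, and so $\|\Theta\|_{C^3}\lesssim\zeta\log(1+t)$. For small $\zeta_0$, the function $\Theta$ is thus admissible in \eqref{prod3}.

\begin{lemma}[Modified profile]\label{lem:nu}
We have
\begin{equation}\label{nu}
i\partial_t\nu=e^{i\delta_k\Theta}(-a_kQ+\mathcal E),\qquad\|\mathcal E\|_{X^1}\lesssim\zeta^2\jp t^{-15/8}.
\end{equation}
Moreover $\|\nu(t)\|_{X^1}\lesssim\zeta$, and $\|\mu(t)\|_{X^j}\lesssim\zeta\jp t^{j/(8n)}$ for $0\le j\le n$.
\end{lemma}

\begin{proof}
The equation holds with $\mathcal E=F-(\delta_k\phi)\mu$. By \eqref{Fsplit},
\[
\mathcal E=\mathcal R+\int_{|\ell|\le1}\delta_kQ(\ell,p)\big(\mu(k-\ell,p)-\mu(k,p)\big)\,d\ell-\mu(k,p)\int_{|\ell|>1}\delta_kQ(\ell,p)\,d\ell .
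\]
For $|\ell|\le1$, Lemma \ref{lem:dk} and \eqref{hslow} give
\[
\|\mu(k-\ell,\cdot)-\mu(k,\cdot)\|_{k,1}\lesssim\zeta_t|\ell|\jp{\ell t}h(t,k).
\]
Since $\kappa_kh(t,k)\le1$, estimates \eqref{Rbound}, \eqref{sharp} and \eqref{ints} bound each of the three terms by $C\zeta\zeta_t\jp t^{-2}$. This proves \eqref{nu}.

Next, $\|a_kQ\|_{k,1}\lesssim\zeta|k|\jp{kt}^{-6}$ and
\[
\|e^{i\delta_k\Theta}\|_{C^1}\lesssim1+\kappa_k\log(1+t)\lesssim\min\{\jp{kt},\log(2+t)\}.
\]
Integrating \eqref{nu} in time gives $\|\nu\|_{X^1}\lesssim\zeta$. In particular $\|\mu\|_{X^0}\lesssim\zeta$, and we interpolate with \eqref{rough}.
\end{proof}

\subsection{Top order estimates for $d=1$}

We now prove Proposition \ref{prop:iter} for $d=1$. Fix $k$, $R\ge1$ and a dyadic number $T_0\in[1,T]$, and let $\cI=[T_0,2T_0]\cap[0,T]$. It suffices to show that
\begin{equation}\label{goal}
\int_\cI[Q\circ\mu]_{k,R}\,ds\lesssim\zeta^2T_0^{1/8}R^{-1/2},
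\end{equation}
since summing over $T_0\le t$ then gives $C\zeta^2t^{1/8}R^{-1/2}$.

For dyadic $L\ge1$, let $Q_L$ and $v_L$ be the restrictions of $Q$ and $v$ to $\{L\le\jp{\ell s}<2L\}$. Set
\[
I_L=\int_\cI s^{-1/2}\|v_L\|_{L^2_\ell}\,ds,\qquad J_L=\int_\cI\|v_L\|_{L^1_\ell}\,ds .
\]
By the Cauchy--Schwarz inequality, $J_L\lesssim L^{1/2}I_L$ and $I_L\lesssim\|v_L\|_{L^2(\cI\times\RR)}$. The pointwise bound \eqref{sharp} gives $I_L\lesssim\zeta L^{11/2-n}$. If $L\ge2$, then $|\ell|$ is comparable to $L/T_0$ on the support of $v_L$, so the integral of $|\ell|^{-1}$ over these $\ell$ is bounded. Hence \eqref{top} with $R=L$ gives $I_L\lesssim\zeta T_0^{1/8}L^{-n-1/2}$. For all $L\ge1$ we thus have
\begin{equation}\label{IJ}
I_L\lesssim\zeta L^{-n-1/2}\min\{T_0^{1/8},L^6\},\qquad\text{and}\qquad\sum_LJ_L\lesssim\zeta .
\end{equation}

We claim that, for $i=n$ and $i=n+1$,
\begin{equation}\label{claim}
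\int_\cI\|Q_L^i\circ\mu\|_{k,0}\,ds+\sum_{j=1}^nJ_LL^{i-j}\sup_\cI\|\mu\|_{X^j}\lesssim\zeta^2T_0^{1/8}L^{i-n-1/2},
\end{equation}
where $Q_L^i=(is\,\partial_pA_\ell)^iQ_L$ is the function of Lemma \ref{lem:prod} with $\alpha$ equal to the integer $i$. By \eqref{prod3} and Lemma \ref{lem:nu}, the first term is at most $C\zeta L^iI_L$, and \eqref{IJ} applies. For the $j$-th summand we use Lemma \ref{lem:nu} and
\[
\min\{T_0^{1/8},L^6\}\le T_0^{(1-j/n)/8}L^{6j/n}.
\]
This bounds it by the right side of \eqref{claim} times $L^{1/2-j+6j/n}$. The last exponent is nonpositive, because $n\ge12$ and $j\ge1$. This proves \eqref{claim}.

\subsubsection*{The case $L\ge R$.}
By \eqref{prod2} and \eqref{claim} with $i=n$,
\begin{equation}\label{case1}
\int_\cI\|Q_L\circ\mu\|_{k,n}\,ds\lesssim\zeta^2T_0^{1/8}L^{-1/2}.
\end{equation}

\subsubsection*{The case $L<R$.}
Split $\mu=\mu_{>R}+\mu_{\le R}$. By \eqref{top}, on $\cI$ and for $0\le j\le n$,
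\[
\|\mu_{>R}\|_{X^j}\lesssim\zeta T_0^{1/8}R^{j-n-1/2},\qquad\|\mu_{\le R}\|_{X^{n+1}}\lesssim\zeta T_0^{1/8}R^{1/2},\qquad\|\mu_{\le R}\|_{X^j}\le\|\mu\|_{X^j}.
\]
Since $L<R$, estimate \eqref{prod1} gives
\begin{equation}\label{case2}
\int_\cI\Big(\|Q_L\circ\mu_{>R}\|_{k,n}+R^{-1}\|Q_L^{n+1}\circ\mu_{>R}\|_{k,0}\Big)\,ds\lesssim J_L\,\zeta T_0^{1/8}R^{-1/2}.
\end{equation}
We apply \eqref{prod2} at order $n+1$ to $Q_L\circ\mu_{\le R}$, and write $\mu_{\le R}=\mu-\mu_{>R}$ in its first term. The summand $j=n+1$ is bounded by $J_L\sup_\cI\|\mu_{\le R}\|_{X^{n+1}}$. The other terms are covered by \eqref{claim} with $i=n+1$ and by \eqref{case2}. Thus
\begin{equation}\label{case3}
R^{-1}\int_\cI\|Q_L\circ\mu_{\le R}\|_{k,n+1}\,ds\lesssim\zeta^2T_0^{1/8}R^{-1}L^{1/2}+J_L\,\zeta T_0^{1/8}R^{-1/2}.
\end{equation}

Summing \eqref{case1} over $L\ge R$, and \eqref{case2} and \eqref{case3} over $L<R$, we obtain \eqref{goal} with the help of \eqref{IJ}. This completes the proof of Proposition \ref{prop:iter}.

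\section{Proof of the main results}

\subsection{Decay and scattering}

For small $\epsilon_0$, Proposition \ref{prop:iter} and continuity give $\zeta\le2\epsilon$ on $[0,T^*)$. By \eqref{high} or \eqref{rough}, and Lemma \ref{lem:local}, we have $T^*=\infty$. Estimate \eqref{mainF} follows from \eqref{high} and \eqref{field} if $d\ge2$, and it is \eqref{sharp} if $d=1$. The Hausdorff--Young inequality then gives \eqref{mainx}.

For $t\ge1$, estimates \eqref{symb} and \eqref{mainF} give
\[
\|a_kQ\|_{L^2_{k,p}}\lesssim\epsilon\big\||k|\jp{kt}^{-N_*}\big\|_{L^2_k}\lesssim\epsilon t^{-1-d/2}.
\]
Note that $X^0\subset L^2_{k,p}$. If $d\ge2$, then $\|F\|_{X^0}\lesssim\epsilon^2t^{-d}$ by \eqref{prod1}, and $d\ge1+d/2$. So $\mu(t)$ converges in $L^2$ at the rate $\epsilon t^{-d/2}$, which is \eqref{mainS}. If $d=1$, then \eqref{nu} shows in the same way that $\nu(t)$ has a limit $\nu_\infty$, with $\|\nu(t)-\nu_\infty\|_{L^2}\lesssim\epsilon t^{-1/2}$.

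\subsection{The logarithmic phase}

Let $d=1$. Since $a_0=0$, estimate \eqref{Flow} shows that $\mu(t,0,\cdot)$ has a limit $u_\infty$, and
\begin{equation}\label{uinf}
\|\mu(t,0,\cdot)-u_\infty\|_{0,n-4}\lesssim\epsilon^2\jp t^{-3/4}\qquad(t\ge0).
\end{equation}
Let $u_*(y,p)$, $y\in\RR$, solve the linear problem
\begin{equation}\label{limit}
i\partial_yu_*=-g'Q_*,\qquad Q_*=e^{iy\omega'}K_0(e^{-iy\omega'}u_*),\qquad u_*(0)=u_\infty .
\end{equation}
This is \eqref{lin} with $r=0$, $e=\operatorname{sgn}y$ and $\tau=|y|$. By Proposition \ref{prop:lin} and \eqref{mix}, we have $\|u_*(y)\|_{0,n-4}\lesssim\epsilon$ and $\|Q_*(y)\|_{C^j}\lesssim\epsilon\jp y^{j-8}$ for $j=0,1$. We define
\begin{equation}\label{defPhi}
\Phi(\xi)=\int_\RR Q_*(y,\xi)\,dy .
\end{equation}

\begin{lemma}\label{lem:comp}
For $t\ge1$ and $0<|k|\le t^{-1/2}$,
\[
\|\mu(t,k,\cdot)-u_*(kt)\|_{k,0}+\|Q(t,k,\cdot)-Q_*(kt)\|_{L^\infty}\lesssim\epsilon\jp{kt}t^{-3/8}.
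\]
\end{lemma}

\begin{proof}
Write $\mathcal Q(s)u=e^{isA_k}K_k(e^{-isA_k}u)$. We have $\|A_k-k\omega'\|_{C^3}\lesssim k^2$ and $|\hw_1(k)-\hw_1(0)|\lesssim|k|$. For $s\le t$ we have $k^2s\le1$, so \eqref{mix} with $r=0$ gives
\begin{equation}\label{Qcomp}
\|\mathcal Q(s)u_*(ks)-Q_*(ks)\|_{L^\infty}\lesssim\epsilon(k^2s+|k|)\jp{ks}^{-3}\lesssim\epsilon|k|\jp{ks}^{-2}.
\end{equation}
Also $|a_k-kg'|\lesssim k^2W_0^{-2}$. Hence $z(s)=\mu(s,k,\cdot)-u_*(ks)$ solves
\[
i\partial_sz=-a_k\mathcal Q(s)z+F+G,\qquad\|G\|_{k,0}\lesssim\epsilon k^2\jp{ks}^{-2}.
\]
At time $\sqrt t$, we compare $\mu(\sqrt t,k,\cdot)$ successively with $\mu(\sqrt t,0,\cdot)$, $u_\infty$ and $u_*(k\sqrt t)$. Lemma \ref{lem:dk}, \eqref{uinf} and \eqref{limit} give
\[
\|z(\sqrt t)\|_{k,0}\lesssim\epsilon\big(|k|t^{9/16}+t^{-3/8}\big).
\]
By \eqref{Flow}, the integral of $\|F+G\|_{k,0}$ over $[\sqrt t,t]$ obeys the same bound. Estimate \eqref{linest} at order zero holds from any initial time, because multiplication by $e^{isA_k}$ preserves $\|\cdot\|_{k,0}$. It gives the bound for $z(t)$. The bound for $Q=\mathcal Q(t)\mu$ then follows from \eqref{Qcomp}.
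\end{proof}

Now $t\phi(t,\xi)=\int Q(t,y/t,\xi)\,dy$. We use Lemma \ref{lem:comp} for $|y|\le t^{1/16}$, and the bound $C\epsilon\jp y^{-7}$ on both integrands elsewhere. This gives $\|t\phi(t)-\Phi\|_{L^\infty}\lesssim\epsilon t^{-1/4}$. So $\Phi$ is real, and for some bounded real function $\Theta_\infty$,
\[
\|\Theta(t)-\Phi\log t-\Theta_\infty\|_{L^\infty}\lesssim\epsilon t^{-1/4}.
\]
Taking $\Omega_t=t\omega+\Theta(t)-\Theta_\infty$ and $\hg_\infty=e^{-i\delta_k\Theta_\infty}\nu_\infty$, we obtain \eqref{mainS} and \eqref{mainP}. Theorem \ref{thm:main} is proved.

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm:opt}(b)]
Let $t\ge1$ and $|k|\le\theta/t$, with $0<\theta<1$. We have $\int_0^t\|F\|_{k,0}\,ds\lesssim\epsilon^2$, by Proposition \ref{prop:iter} if $d\ge2$ and by \eqref{Flow} if $d=1$. Hence $\|\mu(t)-\hg_0\|_{k,0}\lesssim\epsilon\theta+\epsilon^2$. Also $|e^{-itA_k}-1|\lesssim(\theta\jp p)^{1/2}$, and $\jp p^{1/2}W_0^{-1}\in L^2$. It follows that
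\[
|\hr_\gamma(t,k)-\epsilon\hr_{\gamma^0}(k)|\lesssim\epsilon\theta^{1/2}+\epsilon^2 .
\]
Fix $\theta$ small. For small $\epsilon$, the real part of $\hr_\gamma(t,k)$ then has a fixed sign and size at least $c\epsilon$ on $\{|k|\le\theta/t\}$. Let $\chi\ge0$ be a nonzero bump function supported in the unit ball. Pair $\partial^\alpha\rho_\gamma(t)$ with the function whose Fourier transform is $(ik)^\alpha\chi(tk/\theta)$. The pairing has size at least $c\epsilon t^{-2|\alpha|-d}$, and the test function has $L^{q'}$ norm $Ct^{-|\alpha|-d/q}$. H\"older's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}(c)]
Suppose that $\mu(t)$ converges in $L^2$. Comparing the times $t$ and $ct$ as $t\to\infty$, we get $(e^{-i\delta_k\Phi\log c}-1)\nu_\infty=0$ for every $c>0$. Thus $(\delta_k\Phi)\nu_\infty=0$ a.e.

Let $k\to0^\pm$ and $t=|k|^{-9/8}$. Then $\nu_\infty(k,\cdot)-\nu(t,k,\cdot)\to0$ in $L^2_p$ by \eqref{nu}, and $\delta_k\Theta(t)=O(|k|\log t)\to0$. By Lemma \ref{lem:comp}, $\nu_\infty(k,\cdot)\to u_*(\pm\infty)$ in $L^2_p$. Dividing $(\delta_k\Phi)\nu_\infty=0$ by $k$, we obtain $\Phi'u_*(\pm\infty)=0$. On the other hand, \eqref{limit} gives
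\[
u_*(+\infty)-u_*(-\infty)=ig'\Phi .
\]
So $g'\Phi\Phi'=0$. Hence $\Phi^2$ is constant, and so is $\Phi$.

Now let $w_1=w_2=\eta w$. For small $\eta$, (H3) holds, and (H4) holds because $\cL=O(\eta)$. Put $b(p)=(2\pi)^{-1}(\hw(0)-\hw(p))$. Then $K_0u=\eta\,b\star u$, and $b$ is even with $b(0)=0$. Iterating \eqref{volt} for the problem \eqref{limit}, we find
\[
e^{-iy\omega'}Q_*=V_1+V_2+O\big(|\eta|^3\|u_\infty\|_{0,2}\big)\quad\text{in }L^1_yL^\infty_\xi,
\]
with a constant independent of $\eta$, where
\begin{align*}
V_1(y,\xi)&=\eta\int b(\xi-p)e^{-iy\omega'(p)}u_\infty(p)\,dp,\\
V_2(y,\xi)&=\eta^2\iint\frac{b(\xi-p)g'(p)b(p-p')}{\omega'(p)-\omega'(p')}\,u_\infty(p')\big(e^{-iy\omega'(p')}-e^{-iy\omega'(p)}\big)\,dp\,dp' .
\end{align*}
The quotient is smooth since $b(0)=0$. By Fourier inversion,
\[
\int\Big(\int e^{iy(\omega'(\xi)-\omega'(p))}u(p)\,dp\Big)dy=\frac{2\pi u(\xi)}{\omega''(\xi)}.
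\]
Using $b(0)=0$ again, we see that $V_1$ and the second exponential in $V_2$ contribute nothing to $\Phi$. Therefore
\[
\Phi(\xi)=\frac{2\pi\eta^2u_\infty(\xi)}{\omega''(\xi)}\int\frac{b(\xi-p)^2g'(p)}{\omega'(p)-\omega'(\xi)}\,dp+O\big(|\eta|^3\|u_\infty\|_{0,2}\big).
\]
The main term tends to zero as $\xi\to\infty$. At $\xi=0$ the integral equals $\int b^2g'/\omega'\,dp$, which is negative and bounded away from zero as $\eta\to0$. By \eqref{uinf}, $u_\infty=\epsilon\,\widehat{\gamma^0}(0,\cdot)+O(\epsilon^2)$. Hence $\Phi$ is not constant when first $\eta\ne0$ and then $\epsilon>0$ are small.
\end{proof}

\appendix

\section{Oscillatory integral}

The following is the standard dispersive estimate for a convex phase, written on the Fourier side.

\begin{lemma}\label{lem:osc}
Let $t\ge1$, and let $\Psi$ be real with $\nabla^2\Psi\ge ctI$ and $\|\nabla^2\Psi\|_{C^d}\le Ct$. Then $\|e^{-i\Psi}\star u\|_{L^2}\lesssim t^{-d/2}\|u\|_{L^2}$ for $u\in L^1\cap L^2$, with a constant depending only on $c$, $C$ and $d$.
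\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff equal to one near the origin. By Plancherel's theorem and Fatou's lemma, it suffices to bound
\[
\int e^{-i(\Psi(p)+x\cdot p)}\chi(\eta p)\,dp
\]
by a multiple of $t^{-d/2}$, uniformly in $x$ and $0<\eta\le1$. The phase has a unique critical point $p_0$. Substitute $p=p_0+t^{-1/2}z$, which produces the factor $t^{-d/2}$. The new phase $\psi(z)$ satisfies $|\nabla\psi|\ge c|z|$, and its derivatives of orders $2$ to $d+2$ are bounded. The operator $(1+|\nabla\psi|^2)^{-1}(1+i\nabla\psi\cdot\nabla)$ leaves $e^{-i\psi}$ invariant. Its coefficients and their derivatives up to order $d+1$ are $O(\jp z^{-1})$. After $d+1$ integrations by parts, the integrand is $O(\jp z^{-d-1})$.
\end{proof}

\end{document}
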